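\documentclass[10pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=a4paper,left=30mm,right=30mm,top=20mm,bottom=25mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\p}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\QQ}{\mathrm{Q}}
\newcommand{\EQ}{\mathrm{E}_{\mathrm{Q}}}
\newcommand{\tP}{\widetilde{\mathrm{P}}}
\newcommand{\tE}{\widetilde{\mathrm{E}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cr}{Cr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
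\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Critical behaviour of the membrane model on a disordered substrate in dimensions 2 and 3}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the membrane model on $\Z^n$, $n=2,3$, with an i.i.d.\ random pinning potential near height zero. For every strength of the disorder we determine the critical point and the critical behaviour of the quenched free energy. The critical point is the annealed one. At distance $h$ above it, the free energy is of order $h^2/|\log h|^4$ for $n=2$ and equals $h^{14}$ up to logarithmic factors for $n=3$. Without disorder the orders are $h^2$ and $h^{6/5}$. So disorder is marginally relevant in dimension 2, and in dimension 3 it changes the critical exponent from $6/5$ to $14$.
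\end{abstract}
{\footnotesize{\bf 2020 Mathematics Subject Classification.} 60K35, 60K37, 60G15, 82B41, 82B44}

\section{Introduction}

The membrane model is the Gaussian interface whose energy is the squared discrete Laplacian of the height. It describes a sheet that resists bending and has no surface tension. In dimensions $n=2,3$ it is rough: on a box of side $N$ it fluctuates by $N^{(4-n)/2}$, see \cite{MS,CDH}.

Buchholz, Deuschel, Kurt and Schweiger \cite{BDKS} found the price that such a membrane pays for staying on one side of a flat substrate. The logarithm of the probability to be positive on the whole box is of order $-N^{n-1}$. This is a surface term, so the membrane can leave the substrate at no cost in free energy. The next question is when, and how strongly, an attractive substrate holds it back. For a homogeneous substrate Sakagawa \cite{Sak} showed that any attraction gives a positive free energy if $n\ge2$. See \cite{CD} for $n=1$ and \cite{Sch} for the decay of correlations when $n\ge4$.

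Here we treat a random substrate. Whether weak disorder changes a phase transition is a basic question of statistical mechanics, and pinning models are a standard test case for it. The Harris criterion \cite{Har} predicts a change if the homogeneous free energy vanishes with an exponent less than 2. It makes no prediction for the exponent 2, and it does not say what the new behaviour is. For renewal pinning models, relevant or marginal disorder shifts the critical point \cite{DGLT,GLT,BL}, and the smoothing inequality of \cite{GT} bounds the new exponent from below. The results closest to ours concern the gradient model. There the critical point does not move. Giacomin and Lacoin \cite{GL,GL2} proved that the transition becomes quadratic for $n\ge3$, and Lacoin \cite{Lac} that it is of infinite order for $n=2$. Their localization strategy keeps the interface far above the substrate compared with its fluctuations, which are bounded or logarithmic. We know of no earlier result on disordered pinning of the membrane model in dimensions 2 and 3, where the fluctuations are polynomial and the mechanism is different.

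\subsection{Main results}
Let $V_N=[-N,N]^n\cap\Z^n$. Let $\PP_N$ be the law on functions $\psi$ vanishing outside $V_N$ whose density is proportional to $\exp(-\frac12\sum_{x\in\Z^n}|\Delta\psi_x|^2)$. We call $x$ a \emph{contact} if $|\psi_x|\le1$ and write $\delta_x$ for the indicator of this event. Under $\bP$, let $(\omega_x)$ be i.i.d.\ with mean 0 and variance 1, and either Gaussian or bounded. With $\lambda(\beta)=\log\bE e^{\beta\omega_0}$ put
\begin{equation}
Z_N=\EE_N\exp\Big(\sum_{x\in V_N}(\beta\omega_x-\lambda(\beta)+h)\delta_x\Big),\qquad
F(\beta,h)=\lim_{N\to\infty}\frac{\bE\log Z_N}{|V_N|}.
\end{equation}
The limit exists and vanishes for $h\le0$. The annealed free energy is $F(0,h)$, and for small $h>0$
\begin{equation}\label{e:pure}
F(0,h)\asymp h^2\quad(n=2),\qquad F(0,h)\asymp h^{6/5}\quad(n=3).
\end{equation}
These facts are simple, and we include proofs in Lemma \ref{l:exist}. Our result is the following.

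\begin{theorem}\label{t:main}
Let $\beta>0$. There are $c,C,h_0>0$ such that for $0<h<h_0$
\begin{align}
c\,\frac{h^2}{|\log h|^4}&\le F(\beta,h)\le C\,\frac{h^2}{|\log h|^4}&&\text{if }n=2,\\
c\,\frac{h^{14}}{|\log h|^2}&\le F(\beta,h)\le h^{14}|\log h|^C&&\text{if }n=3.
\end{align}
\end{theorem}

Let us explain where these orders come from. A membrane can tilt for free. It can therefore cross the substrate with a large slope $g$, turn around at distance $T$, cross again, and so on. This costs $g^2/T^2$ per site and gives a density $1/(gT)$ of contacts. If each contact earns $h$, the best choice of $T$ yields a free energy of order
\begin{equation}\label{e:heur}
h^2/g^4.
\end{equation}
A contact earns its annealed reward $h$ only if the contact set is so thin and unpredictable that the disorder averages out along it. This forces a minimal slope.

For $n=3$, each site must be a contact with probability at most of order $h$. So we have to use the fluctuations up to the scale $\ell=h^{-2}$. In a cube of side $\ell$, two independent copies of a crossing with slope $g$ share about $\ell^{3/2}/g$ contacts. This number has to be bounded, which gives $g\approx h^{-3}$.

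For $n=2$ the gradient of the field is logarithmically correlated. If $g\ll|\log h|$, it cancels the imposed slope at many points of the crossing. Near those points the disorder is strong, although only by an iterated logarithm. Avoiding them requires $g\asymp|\log h|$.

The lower bound, proved in Section \ref{s:lower}, carries out this strategy. The upper bound, proved in Section \ref{s:upper}, shows that no other strategy does better.

\subsection{Implications for disorder relevance}
By \eqref{e:pure}, dimension 3 is relevant in the sense of Harris and dimension 2 is marginal. Theorem \ref{t:main} shows that disorder changes the transition in both. The new behaviour does not depend on $\beta$ or on the law of $\omega$. In contrast with marginal renewal models, the critical point stays at $h=0$.

The theorem also gives the density of contacts. Let $\varrho(\beta,h)$ be any limit point of $|V_N|^{-1}\bE\,\partial_h\log Z_N$. Convexity in $h$ gives $F(\beta,h)\le h\varrho(\beta,h)\le F(\beta,2h)$, and hence the following.

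\begin{corollary}
Let $\beta>0$. As $h\downarrow0$ we have $\varrho(\beta,h)\asymp h/|\log h|^4$ for $n=2$ and $\varrho(\beta,h)=h^{13+o(1)}$ for $n=3$.
\end{corollary}

We do not determine the power of the logarithm for $n=3$. We also do not treat the model with an additional hard wall, in which crossings are impossible.

\subsection{Notation}
Throughout, $n\in\{2,3\}$ and $\zeta=(4-n)/2$. We write $|x|$ for the maximum norm of a vector, and $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $\ell^2(\Z^n)$. The forward differences form $\nabla u$, and the second forward differences form the matrix $\nabla^2u$. For finitely supported $u$ we have $\|\nabla^2u\|=\|\Delta u\|$. The symbol of $-\Delta$ is $\mu(q)\asymp|q|^2$, and $\int\!\ud q$ is the average over $[-\pi,\pi]^n$.

An \emph{$r$-box} is a cube of the partition of $\Z^n$ into translates of $\{0,\dots,r-1\}^n$. Such scales $r$ are always powers of 2. The limit $N\to\infty$ is taken with all other scales fixed. We therefore discard without comment the sites and boxes whose distance to the boundary is at most a fixed multiple of the largest scale. They contribute $o(|V_N|)$.

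The constants $c,C>0$ may depend on $\beta$ and on the law of $\omega$, but not on $N$, $h$ or the scales.

\section{Preliminaries}

We use the following standard facts. Let $X$ be a centred Gaussian vector with Cameron--Martin norm $\|\cdot\|_X$.
\begin{itemize}
\item If $\Phi\ge0$ is even, then
\begin{equation}\label{e:shift}
\EE\Phi(X+f)\ge e^{-\frac12\|f\|_X^2}\,\EE\Phi(X).
\end{equation}
This follows from the Cameron--Martin formula and $\cosh\ge1$, as in \cite[Section 3.3]{BDKS}.
\item (\v Sid\'ak \cite{Sid}) $\PP(|X_i|\le a_i\ \forall i)\ge\prod_i\PP(|X_i|\le a_i)$.
\item (Talagrand \cite{Tal}) If the law of $Y$ has relative entropy $\cH$ with respect to that of $X$, there is a coupling with $\EE\|Y-X\|_X^2\le2\cH$.
\end{itemize}
We also use the discrete Poincar\'e--Sobolev inequality. For a function $v$ and a cube $Q$ of side $r$ there is an affine function $a$ with
\begin{equation}\label{e:sob}
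r^{-2\zeta}\max_Q|v-a|^2+r^{-2}\sum_Q|\nabla(v-a)|^2\le C\sum_Q|\nabla^2v|^2.
\end{equation}

Let $G_N$ be the covariance of $\PP_N$. The variational formula for the inverse of a quadratic form gives, for $s\ge0$ and $f$ supported in $V_N$,
\begin{equation}\label{e:dom}
(f,(G_N^{-1}+s)^{-1}f)\le\int\frac{|\hat f|^2}{\mu^2+s}\ud q.
\end{equation}
If a centred field $X$ has covariance at most $C(\Delta^2+T^{-4})^{-1}$, Fourier integration gives
\begin{equation}\label{e:incr}
\EE X_x^2\le CT^{2\zeta},\qquad
\EE(X_{x+y}-X_x)^2\le\begin{cases}C|y|^2\log(2+T/|y|)&n=2,\\ C|y|&n=3.\end{cases}
\end{equation}
For $n=3$ the second bound also holds with $T=\infty$, and so for every covariance below $G_N$.

\begin{lemma}\label{l:mass}
Let $X$ be centred Gaussian with covariance at most $G_N$, and let $T\ge1$. Reweight its law by $\exp(-\frac12T^{-4}\|X\|^2)$. The new law is centred Gaussian and satisfies \eqref{e:incr}. Its relative entropy with respect to the old law is at most $C|V_N|T^{-n}$.
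\end{lemma}
\begin{proof}
The new covariance is at most $(G_N^{-1}+T^{-4})^{-1}$. The entropy is at most
\[
\tfrac12\log\det(1+T^{-4}G_N)=\tfrac12\int_0^{T^{-4}}\operatorname{tr}(G_N^{-1}+s)^{-1}\ud s\le C|V_N|\int_0^{T^{-4}}s^{-\zeta/2}\ud s,
\]
by \eqref{e:dom}.
\end{proof}

Next we split off the fluctuations below a given scale. The use of polynomials in the Laplacian follows Bauerschmidt \cite{Bau}.

\begin{lemma}\label{l:dec}
For dyadic $r\ge2$ there are centred stationary Gaussian fields $\p^r$ with the following properties.
\begin{enumerate}
\item[(i)] The covariance of $\p^r$ has range at most $4r$ and spectral density comparable to $(\mu+r^{-2})^{-2}$. In particular $\Var\p^r_x\asymp r^{2\zeta}$.
\item[(ii)] For $r<s$ one can write $\p^s=\p^r+\p^{r,s}$ with independent summands.
\item[(iii)] Under $\PP_N$ one can write $\psi=\p+m^r$ with independent centred Gaussian fields supported in $V_N$, where $\p=\p^r$ on $V_{N-4r}$.
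\item[(iv)] For $f$ supported in $V_{N-4r}$, the variances of $(f,m^r)$ and $(f,\p^{r,s})$ are at most $C\int|\hat f|^2\mu^{-2}\min(1,(r^2\mu)^{-2})\ud q$. In particular the second differences of $m^r$ and $\p^{r,s}$ have variance at most $Cr^{-n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\mu=4n\sin^2\theta$ and $k_r=(\sin r\theta)^4/(r\sin\theta)^4$. This is a polynomial in $\mu$ of degree less than $2r$, and
\[
0\le k_{2r}\le k_r\le\min(1,C(r^2\mu)^{-2}),\qquad1-k_r\asymp\min(1,r^2\mu).
\]
The kernel $\kappa$ with $\hat\kappa=(1-k_r)/\mu$ is thus supported in $V_{2r}$. Put $\p^r=\kappa*\xi$, where $\xi$ is white noise. This gives (i) and (ii).

Let $\p=\kappa*(\xi\one_{V_{N-2r}})$. Since $\|\Delta(\kappa*v)\|\le\|v\|$ for all $v$, the covariance of $\p$ is at most $G_N$. This gives (iii). Finally, (iv) follows from \eqref{e:dom} and $\mu^{-2}-\hat\kappa^2\le2k_r\mu^{-2}$.
\end{proof}

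By (i), the Cameron--Martin norm of $\p^r$ is comparable to the norm given by
\[
\|f\|_r^2=\|\Delta f\|^2+r^{-4}\|f\|^2.
\]
So for each $f\neq0$ we can write
\begin{equation}\label{e:mode}
\p^r=\p'+\tau f,\qquad\tau\text{ centred Gaussian, independent of }\p',\quad\Var\tau\ge c\|f\|_r^{-2}.
\end{equation}
We use two kinds of functions $f$. A smooth bump of height 1 and width $\rho\le Cr$ has $\|f\|_r^2\le C\rho^{-2\zeta}$. For $n=2$, $e\in\R^2$ and $4\le4\rho'\le\rho\le4r$, multiplying $e\cdot y$ by a smooth cutoff in the logarithm of the radius gives a function with
\begin{equation}\label{e:logcut}
f(y)=e\cdot y\ \ (|y|\le\rho'),\qquad f(y)=0\ \ (|y|\ge\rho),\qquad\|f\|_r^2\le\frac{C|e|^2}{\log(\rho/\rho')}.
\end{equation}

\begin{lemma}\label{l:mom}
Let $\psi=m+\p^r$ with $m$ deterministic. Then $\PP(\delta_x=1)\le Cr^{-\zeta}$. If $I$ is finite and $\dist(x,I)\le Cr$, then
\begin{equation}\label{e:lnd}
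\PP(\delta_x=1\mid\psi|_I)\le C(1+\dist(x,I))^{-\zeta}.
\end{equation}
If $L$ is the number of contacts in a subset of a cube of side at most $3r$, then
\begin{equation}\label{e:mom}
\EE L^k\le k!\,(Cr^{n-\zeta})^{k-1}\,\EE L,\qquad k\ge1.
\end{equation}
\end{lemma}
\begin{proof}
For \eqref{e:lnd} apply \eqref{e:mode} with a bump at $x$ that vanishes on $I$. The sum of the right-hand side of \eqref{e:lnd} over the cube is at most $C|I|r^{n-\zeta}$. Induction on $k$ gives \eqref{e:mom}.
\end{proof}

\begin{lemma}\label{l:exist}
The limit $F(\beta,h)$ exists and vanishes for $h\le0$, and \eqref{e:pure} holds.
\end{lemma}
\begin{proof}
Fix $M$. For large $N$ let $S\subset V_N$ be the trace of a union of coordinate hyperplanes, such that $V_N\setminus S$ consists of translates of $V_M$ at mutual distance at least 3, and $|S|\le C|V_N|/M$. For each $x\in S$ pick a coordinate vector $e$ along a hyperplane through $x$. By \eqref{e:dom}, $\psi_x-2\psi_{x-e}+\psi_{x-2e}$ has variance at most 1. Hadamard's inequality now shows that the density of $\psi|_S$ at 0 is at least $(2\pi)^{-|S|/2}$.

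Integrate over $\psi|_S\in[-1,1]^S$ and use the symmetry of this cube. For a function $\Phi\ge0$ of the field off $S$ we get
\[
\EE_N\big(\Phi\,\one_{\{|\psi|\le1\text{ on }S\}}\big)\ge e^{-C|S|}\,\EE_N(\Phi\mid\psi|_S=0).
\]
Given $\psi|_S=0$, the small cubes carry independent copies of $\PP_M$. Hence $F_N=|V_N|^{-1}\bE\log Z_N$ satisfies $\liminf F_N\ge F_M-C/M$, with $C$ depending also on $h$. So the limit exists.

By \cite[Theorem 1.1]{BDKS}, $\PP_N(\psi\ge0)\ge e^{-CN^{n-1}}$. The function $2\cdot\one_{V_N}$ has energy $O(N^{n-1})$. The Cameron--Martin formula and the Cauchy--Schwarz inequality then give a bound of the same form for $\PP_N(\psi\ge2\text{ on }V_N)$. Hence $F\ge0$. Jensen's inequality gives $F\le0$ for $h\le0$.

Lemma \ref{l:mass} and Jensen's inequality give $F(0,h)\ge chT^{-\zeta}-CT^{-n}$ for all $T\ge1$. For the upper bound take $r^{n-\zeta}\asymp c/h$ and condition on $m^r$. The $r$-boxes fall into a bounded number of classes of independent boxes. H\"older's inequality and \eqref{e:mom} give $F(0,h)\le Cr^{-n}$. Thus $F(0,h)\asymp h^{n/(n-\zeta)}$.
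\end{proof}

\section{Lower bounds}\label{s:lower}

It is enough to treat Gaussian disorder. Indeed, let $\omega$ be bounded, so that $\xi=e^{\beta\omega_0-\lambda(\beta)}$ lies in an interval $[a,b]$ with $a>0$. Let $\xi'$ be the corresponding variable for Gaussian disorder of strength $\beta'$. For large $\beta'$ we have $\bE(\xi'-b)_+\ge1-a$. Hence $\bE(\xi-k)_+\le\bE(\xi'-k)_+$ for all $k$, so $\xi$ is below $\xi'$ in the convex order. Since $\log Z_N$ is concave in each of the variables $e^{\beta\omega_x-\lambda(\beta)}$, the free energy is at least that of the Gaussian model at $\beta'$.

\subsection{Comparison with two replicas}
The next inequality is Toninelli's replica coupling \cite{Ton}. We include its proof.

\begin{lemma}\label{l:rep}
Let $\nu$ be a probability measure on $\delta\in\{0,1\}^S$, with $S$ finite, and let $\omega$ be Gaussian. Then
\[
\bE\log\nu\big(e^{\sum_x(\beta\omega_x-\beta^2/2)\delta_x}\big)\ge-\log\nu^{\otimes2}\big(e^{2\beta^2(\delta,\delta')}\big).
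\]
\end{lemma}
\begin{proof}
Put $W_t(\delta)=\sum_x(\sqrt t\beta\omega_x-t\beta^2/2)\delta_x$ and
\[
\phi(t,s)=\tfrac12\bE\log\nu^{\otimes2}\big(e^{W_t(\delta)+W_t(\delta')+s\beta^2(\delta,\delta')}\big).
\]
Gaussian integration by parts gives $\partial_t\phi\le\partial_s\phi$ and $\partial_t\phi(t,0)=-\partial_s\phi(t,0)$. As $\phi$ is convex and increasing in $s$, we get for $t\le1$
\[
-\partial_t\phi(t,0)\le\phi(t,1)-\phi(t,0)\le\phi(0,2)-\phi(t,0).
\]
Gronwall's lemma yields $-\phi(1,0)\le(e-1)\phi(0,2)\le2\phi(0,2)$.
\end{proof}

\subsection{Overlap of steep crossings}
We choose large constants $K_0,K_1,K_2,K_3$ in this order, with $K_1$ an integer, and then take $h$ small. Let $\ell$ be dyadic with $K_2/h\le\ell^\zeta\le2K_2/h$. Put
\begin{align*}
w&=K_0|\log h|,&R&=K_1,&G&=w(R^2,R)&&\text{if }n=2,\\
w&=K_0(\ell|\log h|)^{1/2},&R&=\lceil K_1\ell^{1/2}\rceil,&G&=5w(1,R,R^2)&&\text{if }n=3.
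\end{align*}
Let $g=|G|$ and $T=K_3g^3/h$. Then $h^2/g^4$ has the order of the lower bound in Theorem \ref{t:main}. The direction of $G$ is chosen so that nearby lattice points cannot both be contacts.

Fix a smooth periodic function $\vartheta\colon\R\to[-1,1]$ that changes sign and has $|\vartheta'|=1$ wherever $|\vartheta|\le\frac12$. For $U\in\R$ define the profile
\[
f(x)=gT\,\vartheta\Big(U+\frac{G\cdot x}{gT}\Big)\one_{V_N}(x).
\]
It satisfies $\|\Delta f\|^2\le C|V_N|g^2/T^2+o(|V_N|)$.

Call a function $\chi$ \emph{tame} on an $\ell$-box $b$ if $|\chi|\le gT/8$ on $b$, and $|\chi_x-\chi_y|\le w$ for all $x,y\in b$ with $|x-y|\le\ell^{n-2}$. We fix $K_0$ so that, for every centred Gaussian field satisfying \eqref{e:incr}, each of these inequalities fails with probability at most $h^{100}$. This applies to $\p^\ell$ because $\ell\le T$.

\begin{lemma}\label{l:overlap}
Let $z>0$. If $K_1$ is large enough, depending on $z$, the following holds. Let $m$ be deterministic and tame on $b$, let $\psi=f+m+\p^\ell$, and let $E_b$ be the event that $\p^\ell$ is tame on $b$. Then
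\[
\sum_{\emptyset\ne I\subset b}z^{|I|}\,\PP(E_b,\ \delta_x=1\ \forall x\in I)^2\le Cz\ell^{-\zeta}\sum_{x\in b}\PP(\delta_x=1).
\]
\end{lemma}
\begin{proof}
Suppose that $E_b$ occurs and $b$ contains a contact. Then $|f|\le gT/4+1$ at the contact. Since $\ell/T\to0$, the function $f$ is affine on $b$ with gradient $\pm G$. We show that the terms with $|I|=k$ add up to at most
\begin{equation}\label{e:kterm}
z^k(C/K_1)^{k-1}\,C\ell^{-\zeta}\sum_{x\in b}\PP(\delta_x=1).
\end{equation}
The lemma follows by summing over $k$.

Let $n=3$. The difference $y$ of two contacts satisfies $|G\cdot y|\le2w+2<5w$. So $y_1+Ry_2+R^2y_3=0$, that is, $y=(Ri,Rj-i,-j)$ with $i,j\in\Z$. The sum of $1/|y|$ over such $y$ with $0<|y|\le\ell$ is at most $C\ell/R^2\le C/K_1$. Sum over ordered $k$-tuples and divide by $k!$. By the square of \eqref{e:lnd}, the sum over the $j$-th point gives a factor at most $C(j-1)/K_1$ for $j\ge2$. The first point gives $\sum_x\PP(\delta_x=1)^2$. This proves \eqref{e:kterm}.

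Let $n=2$. The difference $y\ne0$ of two contacts satisfies $|R^2y_1+Ry_2|\le4|y|$. For $R\ge8$ this forces $1\le|y_1|\le|y_2|$ and $|y_2|\ge R/2$. Moreover, the values of $\psi$ along each row of $b$ are $g/2$-separated.

List $I$ as $x^1,\dots,x^k$ by increasing row, and let $\rho_j\in[R/2,\ell]$ be the number of rows from $x^{j-1}$ to $x^j$. By Lemma \ref{l:mom}, one of the two factors $\PP(\dots)$ is at most $C\ell^{-1}\prod_{j\ge2}(C/\rho_j)$.

We sum the other factor over the positions, starting with $x^k$. The point $x^j$ lies in the part $S_j$ of its row within distance $\rho_j$ of $x^{j-1}$. Of the event $E_b$ we keep only the conditions that the values of $\psi$ on each $S_j$ are $g/2$-separated. Apply \eqref{e:mode} with a bump of width of order $\rho_j$ that equals 1 on $S_j$ and vanishes on the row of $x^{j-1}$ and below. The variable $\tau$ affects neither the separation on $S_j$ nor the conditions attached to earlier points. A contact in $S_j$ requires $\tau$ to lie in one of a family of intervals of length 2 with $g/2$-separated centres. As $\Var\tau\ge c\rho_j^2$, the sum over $x^j\in S_j$ gives a factor at most $C(1/\rho_j+1/g)$. Finally,
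\[
\sum_{R/2\le\rho\le\ell}\frac C\rho\Big(\frac1\rho+\frac1g\Big)\le\frac CR+\frac{C\log\ell}g\le\frac C{K_1},
\]
and \eqref{e:kterm} follows.
\end{proof}

\subsection{Change of measure}

\begin{proof}[Proof of Theorem \ref{t:main}, lower bound]
Let $W(\psi)$ be the exponent in $Z_N$. Shift the field by $f$, with $U$ uniform over a period of $\vartheta$. Decompose it as $\p+m$ according to Lemma \ref{l:dec} at scale $\ell$, and reweight the law of $m$ as in Lemma \ref{l:mass}. The Cameron--Martin formula and Jensen's inequality give
\begin{equation}\label{e:jensen}
\log Z_N\ge\EE_{U,m}\log\EE_\p\,e^{W(f+m+\p)-(\Delta f,\Delta\p)}-C|V_N|\frac{g^2}{T^2}-o(|V_N|).
\end{equation}
Here we used that $(\Delta f,\Delta m)$ has mean zero and that $T^{-n}\le g^2/T^2$.

Fix $U$ and $m$, and let $S$ be the union of the $\ell$-boxes on which $m$ is tame. Let $L$ be the number of contacts of $f+m+\p$ in $S$, and let $\bar L=\EE_\p L$. The expected size of $V_N\setminus S$ is at most $h^{90}|V_N|$ for large $N$. If $|m_x+\p_x|\le gT/4$, then $x$ is a contact with probability at least $c/(gT)$ over $U$. Hence
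\begin{equation}\label{e:barL}
\EE_{U,m}\bar L\ge\frac{c|V_N|}{gT}.
\end{equation}

Let $E$ be the event that $\p$ is tame on all these boxes, that $|(\Delta f,\Delta\p)|\le\|\Delta f\|$, and that $L\ge\bar L/2-h^{50}|V_N|$. By \v Sid\'ak's inequality the first two conditions hold with probability at least $\frac12\exp(-h^{90}|V_N|)$.

The boxes fall into a bounded number $J$ of classes of independent boxes. A variable $0\le Y\le1$ satisfies $\EE e^{-Y}\le e^{-\EE Y/2}$. So by H\"older's inequality the third condition fails with probability at most $\exp(-h^{50}|V_N|/(J\ell^n))$. Therefore $\PP(E)\ge\frac14\exp(-h^{90}|V_N|)$ for large $N$.

Let $\nu$ be the law of $(\delta_x)_{x\in S}$ given $E$. Apply H\"older's inequality over the $J$ classes, and in each box expand $\prod_x(1+z\delta_x\delta'_x)$ with $z=e^{2J\beta^2}-1$. Lemma \ref{l:overlap} gives
\[
\log\nu^{\otimes2}\big(e^{2\beta^2(\delta,\delta')}\big)\le-2\log\PP(E)+C\ell^{-\zeta}\bar L.
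\]
By Jensen's inequality we may replace $\omega_x$ by 0 for $x\notin S$. Then Lemma \ref{l:rep} yields
\[
\bE\log\EE_\p\big(\one_Ee^{W}\big)\ge\Big(\frac h2-C\ell^{-\zeta}\Big)\bar L-h^{50}|V_N|-C|V_N\setminus S|+3\log\PP(E).
\]
Choose $K_2$ so that the bracket is at least $h/4$. On $E$ the linear term in \eqref{e:jensen} is $o(|V_N|)$. With \eqref{e:barL} we obtain
\[
F(\beta,h)\ge\frac{ch}{gT}-\frac{Cg^2}{T^2}-Ch^{50}=\Big(\frac c{K_3}-\frac C{K_3^2}\Big)\frac{h^2}{g^4}-Ch^{50}.
\]
A large $K_3$ completes the proof.
\end{proof}

\section{Upper bounds}\label{s:upper}

We compare two laws of the pair $(\omega,\psi)$. Let $L=\sum_{x\in V_N}\delta_x$ and
\[
\ud\tP=e^{\sum_x(\beta\omega_x-\lambda(\beta))\delta_x}\ud\bP\ud\PP_N,\qquad\ud\QQ=\frac{e^{hL}}{Z_N}\ud\tP.
\]
Under $\tP$ the field has law $\PP_N$. Given the field, the $\omega_x$ are independent, with bounded variances and with means $\lambda'(\beta)\delta_x$, where $\lambda'(\beta)>0$. Thus the contacts leave a trace in the disorder. Under $\QQ$, on the other hand, $\omega$ has law $\bP$. If $\cH$ is the relative entropy of $\QQ$ with respect to $\tP$, then
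\begin{equation}\label{e:var}
\bE\log Z_N=h\,\EQ L-\cH.
\end{equation}
We show that erasing the trace costs entropy, except at steep crossings.

\begin{proposition}\label{p:ent}
Let $\ell$ be a large power of 2 and $\Lambda=\log\ell$. Then
\[
\EQ L\le o(|V_N|)+\begin{cases}C\ell\,\big(\cH+\ell^{-2}\Lambda^{-4}|V_N|\big)&n=2,\\ \ell^{1/2}\Lambda^C\big(\cH+\ell^{-7}|V_N|\big)&n=3.\end{cases}
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}, upper bound]
Take the largest $\ell$ with $Ch\ell\le1$ if $n=2$, or with $h\ell^{1/2}\Lambda^C\le1$ if $n=3$. By \eqref{e:var} we get $F\le\ell^{-2}\Lambda^{-4}$ and $F\le\ell^{-7}$, respectively.
\end{proof}

\subsection{Entropy and steep crossings}
We extend $\tP$ and $\QQ$ to the decompositions of Lemma \ref{l:dec}, by sampling these from their conditional law given $\psi$ under $\PP_N$. This changes neither $\cH$ nor the law of $\omega$.

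Let $m$ be one of the fields $m^r$. Suppose that bounded variables $Y_i$ fall into $J$ classes, each of which is independent under $\tP(\cdot\mid m)$. We have $\EQ Y\le\cH$ whenever $\tE e^Y=1$. Applied to each class, this gives
\begin{equation}\label{e:master}
\EQ\sum_i\big(Y_i-\log\tE(e^{Y_i}\mid m)\big)\le J\cH.
\end{equation}
In particular, for events $A_i$ with the same independence property,
\begin{equation}\label{e:events}
\begin{split}
\sum_i\QQ(A_i)&\le J\cH+2\,\EQ\sum_i\tP(A_i\mid m),\\
\EQ\sum_i\tP(A_i\mid m)&\le2J\cH+2\sum_i\QQ(A_i).
\end{split}
\end{equation}

The covariance of $m$ under $\PP_N$ is at most $G_N$, so its Cameron--Martin norm is at least $\|\Delta\cdot\|$. By Talagrand's inequality we can write, under $\QQ$,
\begin{equation}\label{e:T2}
m=m^0+u,\qquad\EQ\|\nabla^2u\|^2\le2\cH,
\end{equation}
where $m^0$ has the Gaussian law that $m$ has under $\PP_N$.

The next lemma is behind the bound \eqref{e:heur}. Let $\Cr(a,g)$ be the number of edges along which $m$ changes by at least $g$ and which join $\{m<a\}$ to $\{m\ge a\}$.

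\begin{lemma}\label{l:cross}
If $m=v+\bar u$ on a cube contained in $V_N$, then for all $a$, counting edges in that cube,
\[
\Cr(a,g)\le CN^{n-1}+\frac Cg\sum_x|\nabla^2\bar u_x|+C\,\#\{x:|\nabla v_x|>g/4\}.
\]
\end{lemma}
\begin{proof}
Take two consecutive counted edges $e,e'$ on a coordinate line. There is an edge $e''$ after $e$, and not after $e'$, on which the increment of $m$ has the sign opposite to that on $e$. Either the increment of $v$ exceeds $g/4$ in absolute value on $e$ or on $e''$, or the increments of $\bar u$ on $e$ and $e''$ differ by at least $g/2$. Now sum over the pairs and the lines.
\end{proof}

\subsection{Dimension 3}
Here the trace is detected by sums of $\omega$ over thin slabs; a linear statistic is also used in \cite{DGLT}. The relevant slopes are much larger than the height scale, so we need to count lattice points in slabs.

\begin{lemma}\label{l:lattice}
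Let $G\in\R^3$, $w>0$ and $B=\{y\in\Z^3:|y|\le r,\ |G\cdot y|\le w\}$. Then $r^3\le(1+3|G|r/w)|B|$. If $|B|\ge r$, then
\begin{equation}\label{e:frost}
\sum_{y'\in B}(1+|y-y'|)^{-1/2}\le C|B|r^{-1/2}\qquad\text{for all }y\in B.
\end{equation}
\end{lemma}
\begin{proof}
Call the intersection of a cube of side $r$ with a slab $\{a\le G\cdot y\le a+w\}$ a cell. By taking differences we see that a cell has at most $|B|$ lattice points. Covering an $r$-box by cells gives the first claim.

For \eqref{e:frost} it suffices to show that $K=\{y\in\Z^3:|y|\le\rho,\ |G\cdot y|\le2w\}$ has at most $C\rho|B|/r$ points when $1\le\rho\le2r$. This is clear if $K$ lies on a line. Otherwise, project $K$ to a coordinate plane that its image spans, and choose $v_1,v_2\in K$ whose projections have the largest determinant in absolute value. In this basis, the projection of every point of $K$ has coordinates in $[-1,1]$.

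Let $t=\lceil r/\rho\rceil$. The $t^2$ translates $K+3iv_1+3jv_2$, $0\le i,j<t$, are disjoint. They lie in $\{|y|\le Cr,\ |G\cdot y|\le Ctw\}$, which is covered by $Ct$ cells. So $t^2|K|\le Ct|B|$.
\end{proof}

Fix a dyadic $r\le\ell$ and a dyadic $R\asymp r\Lambda^{10}$. Write $\psi=m+\p$ with $m=m^R$ and $\p=\p^R$, and put $w=r^{1/2}\Lambda$. For an $r$-box $b$ let $b^+$ be its $10r$-neighbourhood. We call $b$
\begin{itemize}
\item \emph{touched} if it contains a contact, and \emph{heavy} if it contains at least $r^{1/2}\Lambda^{10}$ contacts;
\item \emph{regular} if $|m-a|\le w$ on $b^+$ for some affine function $a$. In that case we select such an $a$ as a function of $m$, denote its gradient by $G$, and define $B$ as in Lemma \ref{l:lattice};
\item \emph{resonant} if it is regular and $|B|\ge r\Lambda^{10}$.
\end{itemize}
A \emph{test set} is the non-empty set of lattice points in the intersection of a cube in $b^+$ with a slab. Let $A_b$ be the event that $\sum_{x\in\Sigma}\omega_x\ge\Lambda|\Sigma|^{1/2}$ for some test set $\Sigma$. Half-spaces cut out only polynomially many subsets of $b^+$, so there are at most $(2r)^C$ test sets. By the sub-Gaussian tail bound,
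\begin{equation}\label{e:false}
\QQ(A_b)=\bP(A_b)\le e^{-c\Lambda^2}.
\end{equation}
On the other hand, if some test set $\Sigma$ contains at least $\Lambda^2|\Sigma|^{1/2}$ contacts, then $\tP(A_b\mid\psi)\ge\frac12$ by Chebyshev's inequality.

\begin{lemma}\label{l:detect}
Let $b$ be regular. If $b$ is not resonant, then
\[
\tP(b\text{ is heavy}\mid m)\le2\tP(A_b\mid m)+\ell^{-20}.
\]
If $b$ is resonant, then
\[
\tP(b\text{ is touched}\mid m)\le\Lambda^C\,\tP(A_b\mid m)+\ell^{-20}.
\]
\end{lemma}
\begin{proof}
All probabilities are conditional on $m$. By \eqref{e:incr}, the event
\[
E=\{\osc_{b^+}\p\le w,\ \max_{b^+}|\p|\le R^{1/2}\Lambda\}
\]
fails with probability at most $e^{-c\Lambda^2}$.

On $E$, all contacts in $b$ lie in the test set $\Sigma=\{x\in b:|a(x)+\p_{x_0}|\le3w\}$, where $x_0$ is any fixed point of $b$. This set is covered by six cells. So if $b$ is not resonant, then $|\Sigma|\le6r\Lambda^{10}$, and the first claim follows.

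Let $b$ be resonant. Choose a maximal family of sites $x\in b$ with $|m_x|\le2R^{1/2}\Lambda$ whose values $m_x$ are $w$-separated. It has at most $C\Lambda^5$ members. If $E$ occurs and $b$ is touched, then $E_x=\{|\psi_x|\le5w\}$ occurs for one of them. So it suffices to show for each member that
\begin{equation}\label{e:Ex}
\tP(E_x)\le C\Lambda\,\tP(A_b)+\ell^{-25}.
\end{equation}

Let $\phi$ be the density of $\p_x$ at $-m_x$. Since $wR^{1/2}\Lambda\le R$, this density changes by at most a bounded factor within distance $10w$ of $-m_x$. Hence $\tP(E_x)\asymp w\phi$, and we may assume $\phi\ge\ell^{-30}$.

Let $Y$ be the number of contacts in the test set $x+B$. On this set $|m_y-m_x|\le3w$, so each site is a contact with probability comparable to $\phi$. On $E$, any such contact implies $E_x$. Thus $\tE(Y\one_{E_x})\ge c|B|\phi$. By \eqref{e:lnd} and \eqref{e:frost}, $\tE Y^2\le C|B|^2r^{-1/2}\phi$. The Paley--Zygmund inequality, conditionally on $E_x$, gives
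\[
\tP\big(Y\ge c|B|/w\mid E_x\big)\ge c\,r^{1/2}/w=c/\Lambda.
\]
As $|B|/w\ge|B|^{1/2}\Lambda^4$, we obtain \eqref{e:Ex}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ent} for $n=3$]
Call a random number \emph{small} if its $\QQ$-expectation is at most $\Lambda^C(\cH+\ell^{-7}|V_N|)+o(|V_N|)$.

Use \eqref{e:T2}. By \eqref{e:incr}, $\osc_{b^+}m^0\le w/2$ outside an event of probability $e^{-c\Lambda^2}$. If this holds and $b$ is not regular, then \eqref{e:sob} gives $\sum_{b^+}|\nabla^2u|^2\ge c$. So the number of irregular $r$-boxes is small.

Given $m$, the events attached to the $r$-boxes fall into $C(R/r)^3\le\Lambda^C$ independent classes. By \eqref{e:events} and \eqref{e:false}, the sum $\sum_b\tP(A_b\mid m)$ is small. Lemma \ref{l:detect} and \eqref{e:events} now show that, for each $r\le\ell$, the number of heavy $r$-boxes and the number of touched resonant $r$-boxes are small.

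Next let $r=\ell$. Call $b$ \emph{steep} if it is regular, not resonant, and contains a site with $|m_x|\le2R^{1/2}\Lambda$. A regular box that is neither resonant nor steep is touched with conditional probability at most $e^{-c\Lambda^2}$. By \eqref{e:events}, the number of touched boxes of this kind is small.

For a steep box, Lemma \ref{l:lattice} gives $|G|\ge g:=c\ell^{3/2}\Lambda^{-9}$. Take a direction $i$ with $|G_i|=|G|$. On each of the $\ell^2$ lines through $b$ in this direction, $m$ changes sign within $b^+$. All its increments there have absolute value at least $|G|-2w\ge g/2$. So there are at most $C\ell^{-2}\Cr(0,g/2)$ steep boxes. Apply Lemma \ref{l:cross} with $v=m^0$, whose increments have bounded variance, and $\bar u=u$. The expected number of steep boxes is at most
\[
C\Lambda^9\ell^{-7/2}(|V_N|\cH)^{1/2}+e^{-cg^2}|V_N|+o(|V_N|),
\]
so this number is small. Altogether, the number of touched $\ell$-boxes is small.

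Finally, assign each contact to the largest non-heavy dyadic box of side at most $\ell$ that contains it. Such a box exists, because single sites are not heavy. It contains at most $\ell^{1/2}\Lambda^{10}$ contacts, and it is either a touched $\ell$-box or one of the eight children of a heavy box. There are $O(\Lambda)$ scales, so $\ell^{-1/2}L$ is small.
\end{proof}

\subsection{Dimension 2}
We first show that a crossing with a small slope can be recognized from the disorder. The quadratic statistic is adapted from Giacomin, Lacoin and Toninelli \cite{GLT}. For a configuration $\psi$, let $\bP_\psi$ be the product law in which $\omega_x$ is tilted by $e^{\beta\omega_x-\lambda(\beta)}$ at the contacts. Note that $\bP_\psi=\bP_{-\psi}$.

\begin{lemma}\label{l:cell}
There is $p>0$ such that for every large dyadic $t$ there is an event $A$, depending on $\omega|_{V_t}$, with $\bP(A)\le C/\log\log t$ and $\EE\,\bP_{\p^t}(A)\ge p$.
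\end{lemma}
\begin{proof}
Let $J(y)=|y|^{-1}(\log(4t/|y|))^{-1/2}$ for $0<|y|\le t$, and $J(y)=0$ otherwise. Then $\gamma=\sum_yJ(y)^2\asymp\log\log t$. Take $\psi=\p^t$, and for $x\in V_t$ put $W_x=\sum_{y\in V_t}J(x-y)\delta_y$.

Condition on a value $\psi_x\in[-1,1]$, and let $0<|y|\le t$. The conditional mean of $\psi_{x+y}$ lies in $[-1,1]$. Its conditional variance is comparable to $J(y)^{-2}$: the upper bound is \eqref{e:incr}, and the lower bound follows from \eqref{e:mode} and \eqref{e:logcut}. So $x+y$ is a contact with probability comparable to $J(y)$, and $\EE(W_x\mid\delta_x=1)\ge c\gamma$.

Condition also on $\psi_{x+y}$, and let $0<|y'|\le|y|$. If $|y'|\le|y|/4$, then \eqref{e:logcut} shows that $x+y'$ is a contact with probability at most $C|y'|^{-1}(\log(|y|/|y'|))^{-1/2}$. By Cauchy--Schwarz, the sum of these bounds against $J(y')$ is at most $C\gamma$. The remaining $y'$ contribute at most $C$, by \eqref{e:lnd}. Hence $\EE(W_x^2\mid\delta_x=1)\le C\gamma^2$, and the Paley--Zygmund inequality gives $\PP(W_x\ge c\gamma\mid\delta_x=1)\ge c$.

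The number of contacts $x\in V_t$ with $W_x\ge c\gamma$ therefore has mean at least $ct$. Its second moment is at most $Ct^2$ by \eqref{e:mom}. A second application of Paley--Zygmund gives $c_1,p>0$, independent of $t$, with
\[
\PP\Big(\sum_{x\in V_t}\delta_xW_x\ge2c_1t\gamma\Big)\ge2p.
\]

Let $X=\sum_{x,y\in V_t}J(x-y)\omega_x\omega_y$ and $A=\{X\ge c_1\lambda'(\beta)^2t\gamma\}$. Since $\bE X^2\le Ct^2\gamma$, we have $\bP(A)\le C/\gamma$. Under $\bP_\psi$ write $\omega=\lambda'(\beta)\delta+\omega'$. Then
\[
X=\lambda'(\beta)^2\sum_x\delta_xW_x+2\lambda'(\beta)\sum_x\omega'_xW_x+\sum_{x,y}J(x-y)\omega'_x\omega'_y.
\]
We have $\sum_xW_x^2\le\gamma(\sum_{V_t}\delta_y)^2$. So after averaging over $\psi$, the last two terms have second moment at most $Ct^2\gamma$. Thus $\EE\,\bP_\psi(A)\ge2p-C/\gamma$.
\end{proof}

We now repeat this test in $\log r$ cells and allow a background slope of order $\log r$. For a function $v$ put
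\[
\cN(v)=\frac{v_0^2}{r^2}+\frac1{r^4\log r}\sum_{V_r}v^2+\sum_{V_r}|\nabla^2v|^2.
\]

\begin{lemma}\label{l:pattern}
For every $K$ there is $C_K$ with the following property. For every $M$ and all sufficiently large dyadic $r$ there is an event $A$, depending on $\omega|_{V_r}$, such that
\[
\bP(A)\le r^{-M},\qquad\EE\,\bP_{v+\p^r}(A)\ge r^{-C_K}\quad\text{whenever }\cN(v)\le K\log r.
\]
\end{lemma}
It is essential that $C_K$ does not depend on $M$.
\begin{proof}
Fix $t$ so large that the event of Lemma \ref{l:cell} has $\bP$-probability at most $e^{-M}$. Let $j=\lceil(\log r)^{1/2}\rceil$, and let $A$ be the intersection of $j^2$ translates of that event, placed on a square grid of spacing $10t$. It depends on a square $Q$ of side at most $Cjt$, and $Q\subset V_{\sqrt r}$ for large $r$. Clearly $\bP(A)\le r^{-M}$. The function $\Phi(\psi)=\bP_\psi(A)$ is even and depends only on $\psi|_Q$. By the finite range of $\p^t$ we have $\EE\Phi(\p^t)\ge p^{j^2}$.

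For dyadic $s$ with $t\le s<r$, let $\theta_s$ be a smooth cutoff at scale $s$ that equals 1 on $Q$ and vanishes outside its $s$-neighbourhood. By Lemma \ref{l:dec}(i) and (iv), $\EE|\nabla^i\p^{s,2s}|^2\le Cs^{2-2i}$ for $i=0,1,2$. So $\EE\|\theta_s\p^{s,2s}\|_s^2\le C(1+j^2t^2/s^2)$. By \eqref{e:shift} and Jensen's inequality,
\[
\EE\Phi(\p^{2s})\ge e^{-C(1+j^2t^2/s^2)}\,\EE\Phi(\p^s).
\]
Multiplying over $s$ gives $\EE\Phi(\p^r)\ge r^{-C}$, with $C$ independent of $t$.

Let $a$ be the affine function that \eqref{e:sob} provides for $v$ on $V_r$. Then $a(0)^2\le Cr^2\cN(v)$ and $|\nabla a|^2\le C\cN(v)\log r$. Cut off $v-a+a(0)$ smoothly at scale $r$, and cut off $a-a(0)$ by \eqref{e:logcut} with $\rho'=\sqrt r$ and $\rho=r$. The sum $f$ of the two functions equals $v$ on $Q$ and satisfies $\|f\|_r^2\le C\cN(v)$. Another application of \eqref{e:shift} completes the proof.
\end{proof}

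\begin{proof}[Proof of Proposition \ref{p:ent} for $n=2$]
Let $0<\varepsilon<1/4$, to be fixed below. Let $r\asymp\ell^\varepsilon$ be dyadic and put $g=\log r$. Write
\[
\psi=m+\p^\ell,\qquad\p^\ell=\p^r+\p^{r,\ell},\qquad m^r=m+\p^{r,\ell},
\]
where $m=m^\ell$. Let $\pi_x=\tP(\delta_x=1\mid m)$. By \eqref{e:mom}, the number $L_b$ of contacts in an $\ell$-box satisfies $\log\tE(e^{sL_b}\mid m)\le2s\sum_{x\in b}\pi_x$ for $s=c/\ell$. So \eqref{e:master} gives
\begin{equation}\label{e:Lpi}
\EQ L\le C\ell\cH+2\,\EQ\sum_x\pi_x+o(|V_N|).
\end{equation}

We split the sum according to the behaviour of $m$ near $x$. Sites with $|m_x|>\ell\Lambda$ have $\pi_x\le e^{-c\Lambda^2}$. By \eqref{e:T2} and Lemma \ref{l:dec}(iv), the expected number of sites $x$ such that $|\nabla^2m|>1/r$ somewhere in $x+V_{2r}$ is at most $Cr^4\cH+\ell^{-10}|V_N|$. Both contributions are within the claimed bound. We call the remaining sites \emph{steep} if $|\nabla m_x|\ge g$, and \emph{gentle} otherwise.

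\emph{Steep sites.} Let $\phi$ be the density of $\p^\ell_0$. At a steep site $\pi_x\le C\phi(a)$ for all $a$ within distance $g$ of $m_x$. One of the edges at $x$ is counted by $\Cr(a,g)$ for all $a$ in an interval of length $g$ with endpoint $m_x$. Therefore
\begin{equation}\label{e:steep}
\sum_{x\text{ steep}}\pi_x\le\frac Cg\int\phi(a)\Cr(a,g)\ud a\le\frac Cg\sup_a\Cr(a,g).
\end{equation}
Let $D\asymp\ell\Lambda^2$ be dyadic. Away from the boundary, the Gaussian field in \eqref{e:T2} can be written as $m^0=v+v'$, where $v$ has the law of $\p^{\ell,D}$ and $v'$ the law of $m^D$ under $\PP_N$. By Lemma \ref{l:dec}(i) and (iv), the increments of $v$ have variance at most $C\log\Lambda$, and $\EE|\nabla^2v'|\le C/D$. Apply Lemma \ref{l:cross} with $\bar u=u+v'$. The $\QQ$-expectation of \eqref{e:steep} is at most
\[
\frac C{g^2}\Big((|V_N|\cH)^{1/2}+\frac{|V_N|}D\Big)+C|V_N|e^{-cg^2/\log\Lambda}+o(|V_N|).
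\]
Once $\varepsilon$ is fixed we have $g\asymp\Lambda$, so this is within the claimed bound.

\emph{Gentle sites.} Let $x$ be gentle. Condition on $m$ and on a value of $\p^\ell_x$ that makes $x$ a contact. This value has modulus at most $2\ell\Lambda$. Consider the variables
\[
\p^r_x,\qquad\p^{r,\ell}_y-\p^{r,\ell}_x,\qquad\nabla^2\p^{r,\ell}_y\qquad(|y-x|\le r).
\]
Before conditioning, their variances are at most $Cr^2$, $Cr^2\Lambda$ and $Cr^{-2}$, respectively. Their covariances with $\p^\ell_x$ are $O(r^2\Lambda)$, by stationarity and \eqref{e:incr}. The conditioning thus increases their second moments by at most $Cr^4\Lambda^4/\ell^2\le r^{-2}$.

Now $m^r_x=\psi_x-\p^r_x$, and $|m_y-m_x|\le Cgr$ for $|y-x|\le r$. So the conditional expectation of $\cN(m^r_{x+\cdot})$ is at most
\[
C\Big(1+\frac{g^2+\Lambda}{\log r}\Big)\le\frac K2\log r
\]
for large $\ell$, with $K$ independent of $\varepsilon$. Call $x$ \emph{flat} if $\cN(m^r_{x+\cdot})\le K\log r$. By Markov's inequality, every gentle site satisfies
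\[
\tP(x\text{ is a flat contact}\mid m)\ge\pi_x/2.
\]

Let $Y_b$ be the number of gentle flat contacts in the $\ell$-box $b$, and let $\pi_b$ be the sum of $\pi_x$ over its gentle sites. Then $\tE(Y_b\mid m)\ge\pi_b/2$, and $\tE(Y_b^2\mid m)\le C\ell\pi_b$ by \eqref{e:mom}. Hence $\log\tE(e^{-sY_b}\mid m)\le-s\pi_b/4$ for $s=c/\ell$. By \eqref{e:master},
\begin{equation}\label{e:gentle}
\EQ\sum_{x\text{ gentle}}\pi_x\le C\ell\cH+4\,\EQ\#\{\text{flat sites}\}.
\end{equation}

Let $A_x$ be the translate by $x$ of the event of Lemma \ref{l:pattern}, with $M=10/\varepsilon$. Then $\tP(A_x\mid m^r)\ge r^{-C_K}$ at each flat site, whereas $\QQ(A_x)=\bP(A_x)\le C\ell^{-10}$. Given $m^r$, these events fall into $Cr^2$ independent classes. By \eqref{e:events},
\[
\EQ\#\{\text{flat sites}\}\le Cr^{C_K+2}\big(\cH+\ell^{-10}|V_N|\big).
\]
Since $C_K$ does not depend on $\varepsilon$, we can fix $\varepsilon$ with $\varepsilon(C_K+2)\le1$. Then \eqref{e:gentle} is within the claimed bound as well, and \eqref{e:Lpi} completes the proof.
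\end{proof}

\end{document}
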